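\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem{ther}{Theorem}
\renewcommand{\thether}{\Alph{ther}}
\theoremstyle{remark}
\newtheorem*{claim}{Claim}
\numberwithin{equation}{section}
\def\Z{\mathbb Z}\def\R{\mathbb R}\def\C{\mathbb C}\def\H{\mathbb H}\def\P{\mathbb P}
\def\G{\Gamma}\def\L{\Lambda}\def\g{\mathfrak g}\def\z{\mathfrak z}\def\m{\mathfrak m}
\def\la{\langle}\def\ra{\rangle}
\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\Av}{Av}\DeclareMathOperator{\re}{Re}

\begin{document}
\title{Incoherence of hyperbolic lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Wise's conjecture that every finite volume hyperbolic manifold of dimension at least four has incoherent fundamental group. We prove the same for ball quotients of complex dimension at least two, compact or not. Hence the coherent lattices of real rank one are exactly the Fuchsian and the Kleinian ones, which is the rank one case of a conjecture of Kapovich. The main tool is a theorem that perturbs finite index subgroups of certain two--dimensional convex cocompact groups into an arbitrary lattice.
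\end{abstract}
\maketitle

\section{Introduction}

A group is \emph{coherent} if all of its finitely generated subgroups are finitely presented. Surface groups have this property, and so do $3$--manifold groups by Scott's theorem \cite{Sc73}. Our subject is its failure for real and complex hyperbolic manifolds of higher dimension.

The usual source of incoherence is an \emph{algebraic fibration}, that is, an epimorphism to $\Z$ with finitely generated kernel. When the second $L^2$--Betti number of the group is positive, that kernel is not finitely presented. Friedl and Vidussi \cite{FV21}, building on \cite{Ka13,Py16}, used algebraic fibrations to prove incoherence for the fundamental groups of most aspherical K\"ahler surfaces with $b_1>0$. The assumption on $b_1$ is what provides the fibration, and one would like to do without it.

For lattices the expected answer is \cite[Conjecture 1.1]{Ka13}: a lattice in a semisimple Lie group should be incoherent unless the group is locally isomorphic to $SL(2,\R)$ or $SL(2,\C)$. The case of $O(n,1)$ is attributed there to Wise. Examples were found in \cite{BM94,KPV08}. Kapovich \cite{Ka13} proved the conjecture for arithmetic lattices in $O(n,1)$ with $n\geq4$, $n\neq7$, for uniform arithmetic lattices of the simplest type in $SU(n,1)$, and for uniform lattices in $SU(2,1)$ with $b_1>0$. These proofs start from a totally geodesic $3$--orbifold or from a nonzero cohomology class, and a general lattice is not known to provide either. We settle the conjecture in real rank one.

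\begin{ther}\label{A}
A lattice in a connected simple Lie group of real rank one with finite center is coherent if and only if the Lie group is locally isomorphic to $SL(2,\R)$ or $SL(2,\C)$.
\end{ther}

The lattice may be uniform or not, and arithmetic or not. In the real case we prove the following.

\begin{ther}\label{B}
Every lattice in $SO_0(n,1)$, $n\geq4$, contains a convex cocompact, virtually special subgroup of cohomological dimension two and positive Euler characteristic. This subgroup is incoherent.
\end{ther}

In the complex case we obtain an algebraic fibration, not of the lattice but of a subgroup of infinite index.

\begin{ther}\label{C}
Every lattice in $PU(n,1)$, $n\geq2$, contains a convex cocompact subgroup that algebraically fibers with a kernel that is not finitely presented.
\end{ther}

In particular, for ball quotients the incoherence theorem of \cite{FV21} holds with no hypothesis on $b_1$, on compactness, or on the dimension $n\geq2$.

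Both results come from Theorem \ref{thm:transfer}. It says that if a convex cocompact group is assembled from virtually free groups and ``flexible'' polygon groups, then every lattice contains a small perturbation of one of its finite index subgroups. This strategy is due to Bowen \cite{Bo09}, who carried it out for free groups; we use his weight equations and, like him, discard long excursions into the cusps. For surface groups, theorems of this kind are due to Kahn and Markovi\'c \cite{KM12}, Hamenst\"adt \cite{Ha15}, and Kahn and Wright \cite{KW21}. From these works we take the idea of solving gluing equations for nearly standard pieces. Our pieces have bounded size and we use no mixing. Matching boundaries in finite covers follows Agol and Wise \cite{Ag13,Wi21}. Amalgamating fibered groups to produce incoherence goes back to \cite{BM94,KPV08}. The group in Section \ref{sec:complex} is a variant of one that Granier \cite{Gr15} embedded in $PU(2,1)$; her example has negative Euler characteristic and would not serve here.

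\subsection*{Structure of the paper}
Section \ref{sec:transfer} contains the perturbation theorem. Section \ref{sec:real} constructs a group of positive Euler characteristic in $SO_0(4,1)$ to which it applies, and proves Theorem \ref{B}. Section \ref{sec:complex} contains the proofs of Theorems \ref{C} and \ref{A}.

\section{Perturbing graphs of groups into lattices}\label{sec:transfer}

In this section $G$ is $SO_0(n,1)$ with $n\geq3$ or $U(n,1)$ with $n\geq2$, with a left invariant Riemannian metric. We write $\g$ for its Lie algebra and $\H$ for its symmetric space, and fix $o\in\H$. A representation in $G$ is \emph{convex cocompact} if its orbit map to $\H$ is a quasi--isometric embedding.

A \emph{polygon group} is a free product $R=\la a_1\ra*\dots*\la a_p\ra$ of $p\geq3$ cyclic groups of the same order $q\geq3$. Indices are taken modulo $p$, and $W_i=\la a_{i-1},a_i\ra$. Given $\rho\colon R\to G$, let $\z_i\subset\g$ be the fixed space of $\Ad\rho(a_i)$, and let $Z=\{\xi\in\g^p\mid\sum\xi_i=0\}$. We call $\rho$ \emph{flexible} if there is an automorphism $J$ of $G$ with $J^p=1$ and $J\rho(a_i)=\rho(a_{i+1})$, and if the following hold.
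\begin{itemize}
\item[(F1)] No nonzero $J$--invariant linear form on $\g$ vanishes on $\z_1$.
\item[(F2)] There is a nondegenerate centered Gaussian measure on $Z$ under which the law of each $\xi_i$ is $\Ad\rho(a_i)$--invariant.
\end{itemize}
By averaging its covariance we may take the Gaussian to be $J$--invariant, where $J$ also shifts the indices.

Let $\L$ be the fundamental group of a finite connected bipartite graph of groups with two kinds of vertices. A \emph{rigid} vertex carries a finitely generated virtually free group. A \emph{polygon} vertex carries a polygon group, and has exactly $p$ edges, which carry $W_1,\dots,W_p$. We call $(\L,\rho)$ a \emph{flexible model} if $\rho\colon\L\to G$ is convex cocompact on $\L$ and on each vertex group, and flexible on each polygon group.

Wise's hierarchy theorem says that a hyperbolic group is virtually special if it is a graph of virtually special groups with quasiconvex edge groups (\cite{Wi21}, \cite[Theorem 10.2]{AGM16}). So $\L$ is virtually special. Its virtual cohomological dimension is at most two.

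An \emph{$\epsilon$--perturbation} is a map $\Phi\colon\L\to G$ with $d(\Phi(\lambda s),\Phi(\lambda)\rho(s))\leq\epsilon$ for all $\lambda$ and all $s$ in a fixed finite generating set. For small $\epsilon$ the local--to--global principle for quasigeodesics shows that the maps $\lambda\mapsto\Phi(\lambda)o$ are uniform quasi--isometric embeddings. Seen from $\Phi(1)o$, their limit sets are uniformly porous. Otherwise, moving the base point and passing to a limit, we would obtain a perturbation whose limit set has interior, whereas $\dim\partial\L\leq1$ by \cite{BeM91}. Hence the measure of the $\eta$--neighborhood of these limit sets tends to zero with $\eta$, uniformly.

\begin{theorem}\label{thm:transfer}
Let $(\L,\rho)$ be a flexible model, $\G<G$ a lattice, and $\epsilon>0$ small. There are an $\epsilon$--perturbation $\Phi$, a torsion--free finite index subgroup $\L'\leq\L$, and a convex cocompact embedding $\varphi\colon\L'\to\G$ with $\Phi(\lambda'\lambda)=\varphi(\lambda')\Phi(\lambda)$ for $\lambda'\in\L'$, $\lambda\in\L$. Moreover, there are two such subgroups $\varphi(\L')$ with different limit sets and nonelementary intersection.
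\end{theorem}

We may assume that $\G$ is torsion--free. Let $\Omega=\G\backslash G$, with Haar probability measure $dx$. Fix disjoint horoballs at the cusps, and let $h(x)$ be the depth of $xo$ in them, with $h=0$ outside. The sets $\Omega_T=\{h\leq T\}$ are compact connected deformation retracts of $\Omega$. If $\G$ is uniform then $h=0$, and everything said below about cusps is vacuous.

Fix a polygon group $R$. A \emph{tile} is a tuple $(x_1,\dots,x_p)\in G^p$. Its \emph{corners} are the $x_i$, its \emph{sides} are the pairs $(x_i,x_{i+1})$, and its \emph{shape} is the tuple of elements $g_i=x_i^{-1}x_{i+1}$. Shapes satisfy $g_1\cdots g_p=1$, and we give the space of shapes the Haar measure of $G^{p-1}$.

The Gaussian in (F2) defines a Euclidean norm on $Z$. Let $|\cdot|_i$ be the quotient norm on $\g$ under $\xi\mapsto\xi_i$, and put $K_i(t)=\exp\{|\eta|_i\leq t\}$. This set is invariant under conjugation by $\rho(a_i)$. Let $S(t)$ be the set of shapes with all $g_i\in K_i(t)$.

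If $\xi\in Z$ is the shortest vector with a given $\xi_i\neq0$, then $|\xi_j|_j<|\xi_i|_i$ for $j\neq i$. Indeed, equality would make $\xi$ orthogonal to the kernels of both projections, and these kernels span $Z$. So there are $\theta\in(\frac12,1)$ and $c>0$ such that, for small $t$,
\begin{equation}\label{contract}
\parbox{0.82\textwidth}{every $g_i\in K_i(t)$ extends to a shape whose other entries $g_j$ are at distance at least $ct$ from the complement of $K_j(\theta t)$.}
\end{equation}

\begin{lemma}\label{lem:shapes}
For small $r$ there is a probability measure $\nu$ on $S(r)$, with density between two positive constants, whose $i$--th marginal is invariant under conjugation by $\rho(a_i)$ for each $i$.
\end{lemma}

\begin{proof}
Consider families $F_i\in L^1(K_i(r))$ such that $F_{i+1}\circ J=F_i$ and $F_i$ sums to zero on each orbit of conjugation by $\rho(a_i)$. Put
\[\Sigma F=\sum_iF_i(g_i),\qquad\sigma=\int_{S(r)}(\Sigma F)^+,\qquad I(t)=t^{-d}\int_{K_1(t)}|F_1|,\]
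where $d=\dim G$. We claim that $I(r)\leq C\sigma$ with $C$ independent of $F$.

Integrate $F_1^+\leq(\Sigma F)^++\sum_{j>1}|F_j|$ over the shapes with $g_1\in K_1(t)$ and $g_j\in K_j(\theta t)$. Using \eqref{contract} and $\int|F_1|=2\int F_1^+$, we get
\[I(t)\leq C_0I(\theta t)+C_0t^{-(p-1)d}\sigma\qquad(t\leq r).\]
Suppose the claim fails, and let $t_k=\theta^kr$. By this inequality there are families $F^k$ with $I(t_k)=1$, $t_k^{-(p-1)d}\sigma\leq1/k$, and $I(\theta^{-j}t_k)\leq(2C_0)^j$ for $j\leq k$. A subsequence of the functions $f^k_i(\eta)=F^k_i(\exp t_k\eta)$ converges weakly to signed measures $f_i$ on $\g$ of polynomial growth. Each $f_i$ has zero average under $\Ad\rho(a_i)$.

The rescaled spaces of shapes converge smoothly to $Z$, so $\sum f_i(\xi_i)\leq0$ on $Z$. By (F2) this measure has integral zero against the Gaussian density, so it vanishes. Since $p\geq3$, differentiating shows that the $f_i$ are affine functions with a common linear part. The zero averages and (F1) then give $f_i=0$.

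Also, the rescaled $\Sigma F^k$ tend to zero in $L^1_{loc}$, because they do so weakly and their positive parts do so in norm. Integrate them against a bump function in $(\xi_2,\dots,\xi_{p-1})$. This expresses $f^k_1(\xi_1)$ as a term that tends to zero in $L^1_{loc}$, plus pairings of the other $f_j^k$ with a precompact family of test functions. Hence $f_1^k\to0$ in $L^1_{loc}$, contradicting $I(t_k)=1$.

The claim gives $-\int\Sigma F\leq C'\int(\Sigma F)^+$. By the Hahn--Banach theorem there is a function $0\leq u\leq C'$ on $S(r)$ with $\int(1+u)\Sigma F=0$ for all $F$. Average $1+u$ under $J$ and normalize to obtain $\nu$. By symmetry, $\nu$ annihilates $\Sigma F$ also without the condition $F_{i+1}\circ J=F_i$. This is the required invariance.
\end{proof}

By \eqref{contract}, the marginal densities of $\nu$ are also bounded above and below on $K_i(r)$. Let $\mu_0=dx\otimes\nu$, a measure on tiles modulo $\G$.

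Next we turn $\nu$ into a random perturbation of $\L$. Choose a polygon vertex in each $\L$--orbit of the Bass--Serre tree. If $R$ is its stabilizer, let $v_1,\dots,v_p$ be the neighbors fixed by $W_1,\dots,W_p$, and $D_1,\dots,D_p$ their stabilizers. We call $(\lambda v_1,\dots,\lambda v_p)$ a \emph{face}. The faces in one coset $\lambda R$ are glued along their sides, $q$ at a time, in a tree--like pattern. Different cosets meet in at most one vertex.

A \emph{configuration} is a family $\gamma_v\in G$, indexed by the rigid vertices, such that for every face the tile $x_i=\gamma_{\lambda v_i}\rho(\lambda)$ has shape in $S(r)$. Fixing a rigid vertex $v_0$, it defines the $O(r)$--perturbation $\Phi(\lambda)=\gamma_{\lambda v_0}\rho(\lambda)$. We choose the shapes at random, independently in different cosets. Within a coset we start from one face with law $\nu$, and sample each further face from $\nu$ conditioned on the side already chosen. By Lemma \ref{lem:shapes} this law is consistent and $\L$--invariant. The shapes determine the configuration once one $\gamma_v$ is prescribed.

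From now on $M\to\infty$ is a parameter, and $o(1)$ refers to this limit, with $r$ fixed. Given a horoball, let $\mathcal R$ be the event that $\Phi(\L)o$ has no point at depth greater than $M$ in it. If $v$ is a rigid vertex with stabilizer $D$ and $h(x)>0$, put $\phi_D(x)=\P(\mathcal R\mid\gamma_v=x)$, using the horoball that contains $xo$. Put $\phi_D(x)=1$ if $h(x)=0$.

The function $\phi_D$ has compact support in $\Omega$. It satisfies $\phi_D(x\rho(s))=\phi_D(x)$ when $s\in D$ and the two points lie over the same horoball. Since limit sets have measure zero, $\|1-\phi_D\|_{L^1}=o(1)$. The next lemma says that discarding deep excursions affects the corners of a tile almost independently.

\begin{lemma}\label{lem:cusp}
Fix $T$. Uniformly over the tiles with shape in $S(r)$ and $1\leq h(x_1)\leq T$,
\[\P(\mathcal R\mid x_1,\dots,x_p)=(1+o(1))\prod_i\phi_{D_i}(x_i).\]
\end{lemma}

\begin{proof}
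Let $\tau=(v_1,\dots,v_p)$, let $\mathfrak p$ be the center of the horoball, and base Gromov products at $x_1o$. Put $k_i=\sup_{s\in D_i}(x_i\rho(s)o\mid\mathfrak p)$. The $D_i$ are quasiconvex and have pairwise finite intersections, so at most one $k_i$ exceeds a uniform constant $k_0$. Call $\lambda$ \emph{deep} if $\Phi(\lambda)o$ has depth greater than $M$ in the horoball. In that case $(\Phi(\lambda)o\mid\mathfrak p)\geq M-O(1)$.

If $\lambda v_0$ is not a corner of $\tau$, follow the tree--like pattern of faces from $\tau$ to $\lambda v_0$, and let $\tau_\lambda$ be the last face that shares a corner with $\tau$. Then $\lambda v_0$ is one of the corners of $\tau_\lambda$ outside $\tau$, or is separated from $\tau$ by these corners. Cosets of edge groups are quasiconvex and separate $\L$, and distinct ones in a polygon group have bounded projections to each other. Hence the nearest point projection of $\lambda$ to $D_i$ is at bounded distance from $\tau_\lambda$ if $v_i$ is a corner of $\tau_\lambda$, and from the identity otherwise.

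\begin{claim}[1]
For fixed $k$, $\P(\mathcal R\mid x_1,\dots,x_p)\to1$ uniformly over the tiles with all $k_i\leq k$.
\end{claim}

For large $M$, a deep $\lambda$ has $\lambda v_0\notin\tau$, and its projections to all the $D_i$ are bounded in terms of $k$. So $\tau_\lambda$ belongs to a finite set of faces depending only on $k$. Fix one of them. Given $x_1,\dots,x_p$, the positions of its corners outside $\tau$ have bounded joint density. Let $v$ be one of these corners. The part of the configuration behind them, taken relative to $\gamma_v$, depends only on the shapes of the sides joining them and on independent choices. For each value of that part, it contains a deep point only if $\gamma_v^{-1}\mathfrak p$ is within $o(1)$ of a uniformly porous set. Such $\gamma_v$ have Haar measure $o(1)$, and the claim follows from Fubini's theorem.

\begin{claim}[2]
For each $\eta>0$ there is $k$ such that, if $k_i>k$ and $M$ is large, then $|\P(\mathcal R\mid x_1,\dots,x_p)-\phi_{D_i}(x_i)|\leq\eta\,\phi_{D_i}(x_i)$.
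\end{claim}

Choose $s\in D_i$ with $(x_i\rho(s)o\mid\mathfrak p)>k$. In every configuration with the given $x_i$, a deep $\lambda$ has Gromov product at least $ck-O(1)$ with $s$ in $\L$, and so does its projection to $D_i$. Consequently, given $x_i$, the event $\mathcal R$ depends on the shapes in the coset $R$ only through the faces beyond a single side at $v_i$. This side is determined by $x_i$, and its distance from $\tau$ tends to infinity with $k$.

The shapes of the successive sides between $\tau$ and this side form a Markov chain. Its transition densities are bounded above, and its stationary densities are bounded below. By \eqref{contract} it reaches a fixed small ball in boundedly many steps, with density bounded below. This is Doeblin's condition. So the ratio between the conditional density of the far side, given the shape of $\tau$, and its stationary density tends uniformly to $1$ as $k\to\infty$. This proves the claim.

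Finally, suppose $k_j\leq k$ for one index $j$. Given $x_j$, the probability that another corner has $k_l>k'$ tends to zero uniformly as $k'\to\infty$, again by porosity and bounded density. Averaging Claim (1) therefore gives $\phi_{D_j}(x_j)\to1$ uniformly. Since at most one $k_i$ exceeds $k_0$, the two claims give the lemma.
\end{proof}

We now replace the action of each rigid group on $\Omega$ by a finite one. This is a version of Bowen's theorem \cite{Bo09}.

\begin{lemma}\label{lem:labels}
For each rigid vertex group $D$ there is a set $\widetilde N$ of \emph{labels} with a free left action of $\G$ and a commuting right action of $D$, such that $N=\G\backslash\widetilde N$ is finite. There is also a $\G$--equivariant family of measures $\kappa_n$ on $G$, $n\in\widetilde N$, with $D$--invariant masses $m(n)>0$ and marked points $\pi(n)\in\operatorname{supp}\kappa_n$. They have the following properties, for each fixed $s\in D$.
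\begin{enumerate}
\item The supports have diameter $o(1)$, and $d(\pi(ns),\pi(n)\rho(s))=o(1)$.
\item $\sum\kappa_n=\phi'\,dx$, where $0\leq\phi'\leq1$ and $\|1-\phi'\|_{L^1(\Omega)}=o(1)$. The integral of $\phi'$ is the same for all $D$.
\item Above a height independent of $M$ and $r$, we have $\phi'=\phi_D$ and $\kappa_{ns}=\kappa_n\rho(s)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Lower each $\phi_D$ by $o(1)$ on a fixed ball in $\Omega_0$ to make their integrals equal, and call the result $\phi$. First let $D$ be free. For a basis element $s$, the measure $\phi\,dx$ and its translate by $\rho(s)$ agree outside a fixed $\Omega_T$. On this compact connected set they have equal mass, and their densities tend to $1$ in $L^1$. So they have a coupling that is diagonal outside $\Omega_T$ and moves points by $o(1)$.

Where $\phi>0$, the orbit $x\rho(D)o$ stays at depth at most $M+O(1)$ in the horoball. By quasiconvexity it meets the horoball in a set whose diameter is bounded in terms of $M$. Hence $\{\phi>0\}$ has a finite Borel partition into arbitrarily small cells such that, above a fixed height, each $\rho(s)^{\pm1}$ maps cells onto cells.

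The couplings give, for each $s$, a nonnegative matrix indexed by cells, whose row and column sums are the masses of the cells. These are linear equations with integer coefficients. So our solution is a positive combination of nonnegative integer solutions with no larger support. Each integer solution is realized by a finite set that maps to the set of cells and has one permutation for each $s$. Let $N$ be the union of these sets, and let $m$ be the coefficient in the combination. Let $\kappa_n$ be the restriction of $\phi\,dx$ to the cell of $n$, scaled to have mass $m(n)$. Everything lifts to $G$, because we may take the cells smaller than the injectivity radius on the support of $\phi$.

In general, apply this to a free subgroup $D_0$ of finite index and induce. For $t$ in a transversal put $\kappa_{(n,t)}=\kappa_n\rho(t)/[D:D_0]$.
\end{proof}

We make this choice once for each $\L$--orbit of rigid vertices. For a conjugate $t^{-1}Dt$ we use the same labels, with the measures $\kappa_n\rho(t)$. Each polygon group thus has label sets $\widetilde N_1,\dots,\widetilde N_p$, with masses $m_i$ and densities $\phi_i'$. From now on, tiles and sides are tuples of labels modulo $\G$, with shapes computed through $\pi$. The element $a_i$ acts diagonally on $i$--th sides. Put $r'=\theta^{1/3}r$ and $r''=\theta^{-1/3}r$, so that $\theta r''<r'$.

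\begin{proposition}\label{prop:gluing}
For small $r$ and large $M$ there is a nonnegative measure $\mu$ on tiles with shape in $S(2r)$ whose $i$--th corner marginal is $m_i$ and whose $i$--th side marginal is $a_i$--invariant, for all $i$. It is positive on every tile over $\Omega_1$ with shape in $S(r')$.
\end{proposition}

\begin{proof}
The heights used below are independent of $M$ and $r$. We take $r$ much smaller than the injectivity radius up to these heights. Densities are taken with respect to products of the $m_i$, and a signed measure is \emph{small} if its density is uniformly $o(1)$.

Choose $T_*$ above the heights in Lemma \ref{lem:labels}(3). On tiles in $\G\backslash G^p$ consider the measure that equals $\prod\phi_i'(x_i)\,\mu_0$ where $h(x_1)\leq T_*$, and $\P(\mathcal R\mid x_1,\dots,x_p)\,\mu_0$ elsewhere. Replace each corner independently by a label $n$, with probability $d\kappa_n/(\phi'_i\,dx)$. Call the result $\mu_1$.

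Let $\Av$ denote averaging over $\la a_i\ra$, and let $e_i=(\Av-1)\partial_i\mu_1$, where $\partial_i$ is the $i$--th side marginal. For a suitable $T_0$ we have:
\begin{itemize}
\item[(i)] up to any of our heights, $\mu_1$ has density bounded below on the tiles with shape in $S(r')$;
\item[(ii)] the corner marginals of $\mu_1$ differ from the $m_i$ by small measures supported over $\Omega_{T_0}$;
\item[(iii)] $e_i$ is supported over $\Omega_{T_0}$, on shapes in $K_i(r'')$, and $|e_i|$ has small corner marginals.
\end{itemize}
Indeed, above $T_0$ there is no error, by the $\L$--invariance of the random configuration and Lemma \ref{lem:labels}(3). Below our heights, Lemma \ref{lem:cusp} shows that the density of $\mu_1$ is a local average of that of $\mu_0$, up to a factor $1+o(1)$. Lemma \ref{lem:labels}(2) then gives (ii), and shows that the density of $\partial_i\mu_1$ is a local average of that of the $i$--th marginal of $\nu$, up to $o(1)$. The latter density is conjugation invariant. Approximating it in $L^1$ by continuous invariant functions gives (iii).

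To remove these errors, partition the region below our heights into \emph{blocks}. These have null boundary, positive volume and diameter much smaller than $r$, and they do not depend on $M$. Their $m_i$--masses are bounded below. A \emph{cone} over a measure on $i$--th sides is formed as follows. For each other corner choose a block, depending on the blocks of the two ends, and distribute these corners independently in their blocks, proportionally to the masses.

Write $\partial=(\partial_1,\dots,\partial_p)$. A tuple of measures on sides is a \emph{cycle} if consecutive entries have the same marginal on their common corner. The \emph{flux} of a measure on sides is its vector of integrals, along short paths, of fixed closed forms representing a basis of $H^1(\Omega;\R)$. The flux of a tuple is the sum of those of its entries. Boundaries are cycles with zero flux. We need three facts about measures supported over some $\Omega_T$; the measures they produce are supported over $\Omega_{T+1}$.
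\begin{itemize}
\item[(a)] Small measures on the $N_i$ of equal total mass are the corner marginals of a small measure on tiles with shape in $S(r')$.
\item[(b)] Two small measures on $N_i$ and $N_{i+1}$ of equal total mass are the marginals of a small measure on sides with shape in $K_i(\theta r')$. Its flux can be any prescribed vector of size $o(1)$.
\item[(c)] A small cycle with zero flux and shapes in the $K_i(r')$ is the boundary of a small measure on tiles with shape in $S(r')$.
\end{itemize}

For (a), the difference between a corner measure and its blockwise average is realized by putting the other corners in the same block. What remains is a problem on the finite set of blocks. It is solvable because $\Omega_T$ is connected, and the difference of two tiles that differ in one corner moves mass between neighboring blocks. The same argument gives (b), where we adjust the flux by closed paths of blocks.

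For (c), use \eqref{contract} to subtract boundaries of cones a bounded number of times, until all shapes have size at most $\epsilon_0r$, for a small constant $\epsilon_0$. By the construction in (a) we can then make all corner marginals zero. Now take the cone over the $i$--th entry, with all new corners in the block of the second end. Its boundary is that entry plus a term on $(i-1)$--th sides. The new term has zero marginals, and its density is constant on blocks in the first variable. By repeating this, we move everything to first sides and make the density constant on blocks in both variables. We are left with a $1$--cycle in a fixed finite bipartite graph of blocks. It is null--homologous in $\Omega_T$, because its flux is zero. Subdividing a bounding chain, we write it as a combination of cycles of diameter $O(\epsilon_0r)$, with coefficients $o(1)$. Each of these is the boundary of its cone with all new corners in one block. This proves (c).

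By (a) and (ii) we may assume that the corner marginals of $\mu_1$ are exactly the $m_i$; properties (i) and (iii) persist. Then $e_i$ has zero marginals. On measures with zero marginals, $a_i$ preserves the flux. Indeed, $\rho(a_i)$ is joined to the identity by a path, so moving a side by $a_i$ changes the integral of a closed form by a function of the first end plus a function of the second. As $\Av e_i=0$, the flux of $e_i$ is zero.

Put $s_i=q\Av|e_i|$. It is invariant, has small marginals, and satisfies $e_i+s_i\geq0$. By (b) there is a small $c_i^0$ with the same marginals and flux as $s_i$. Put $c_i=\Av c_i^0$. Then $s_i-c_i=\Av(s_i-c_i^0)$ is invariant, with zero marginals and zero flux.

Let $\sigma_i\geq0$ be a cone over $e_i+s_i$ whose other sides have shapes in the $K_j(r')$. Its marginals on those other sides are small, because $e_i+s_i$ has small corner marginals. Hence $(e_i+s_i-c_i)_i-\partial\sum\sigma_i$ is a small cycle with zero flux. By (c) it equals $\partial\sigma$ with $\sigma$ small. The measure $\mu=\mu_1+\sum\sigma_i+\sigma$ has the required positivity by (i), and $\partial_i\mu=\Av\partial_i\mu_1+s_i-c_i$. This is invariant and has marginals $m_i$ and $m_{i+1}$.
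\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:transfer}]
The conditions in Proposition \ref{prop:gluing} for all polygon groups, together with the invariance of the masses, form a finite homogeneous linear system over $\Z$ in the unknowns $\mu$ and $m$. Choose a nonnegative integer solution with the same support.

Let $X_D$ consist of $m(n)$ copies of each $n\in N_D$. Let $X_R$ consist of $\mu(x)$ copies of each tile $x$. Since $\partial_i\mu$ is invariant, the action of $\la a_i\ra$ on sides lifts to $X_R$. So $X_R$ is an $R$--set. For an edge $e$ between $R$ and $D$, with group $W_e$, the sets $X_R$ and $X_D$ map $W_e$--equivariantly to $N_D$, with fibers of the same sizes.

The subgroups $W_i$ form an almost malnormal collection in $R$. Wise's malnormal special quotient theorem \cite{Wi21,AGM16}, with \cite{Os07}, gives finite index subgroups $\dot W_i\leq W_i$ with the following property. For any finite index normal subgroups $W_i'\unlhd W_i$ contained in $\dot W_i$, there is a finite index normal subgroup $R'\unlhd R$ with $R'\cap W_i=W_i'$ for all $i$.

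For each rigid $D$ choose a finite index normal subgroup $D'$ so deep that each $W_e'=D'\cap W_e$ lies in $\dot W_e$ and acts trivially on $X_R$ and $X_D$. Then choose the groups $R'$ accordingly. The sets $X_R\times R/R'$ and $X_D\times D/D'$ are free $W_e/W'_e$--sets over $N_D$, with proportional fibers. Take multiples of all these sets so that they have the same cardinality. They are then isomorphic over $N_D$ along every edge, and a choice of isomorphisms defines a finite $\L$--set $Y$.

The actions lift from $\G$--orbits of labels to labels. We obtain a set $\widetilde Y$ with a free left $\G$--action, a commuting right $\L$--action, and $\G\backslash\widetilde Y=Y$. For $y\in\widetilde Y$ let $\Phi(\lambda)$ be the marked point of the label of $y\lambda$ at $v_0$. This is an $O(r)$--perturbation. On the stabilizer of $\G y$ define $\varphi$ by $y\lambda=\varphi(\lambda)y$, and restrict to a torsion--free subgroup of finite index. This proves the first statement.

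For the second, fix a polygon group and a label $n_1\in\widetilde N_1$ over $\Omega_0$. Consider all $y$ whose tile has first corner $n_1$. The resulting subgroups of $\G$ all contain finite index subgroups of the nonelementary group $\{\gamma\mid\gamma n_1\in n_1D_1\}$. If $n_2$ is the second corner of $y$, then the limit set for $y$ contains that of $\pi(n_2D_2)o$, which is within $o(1)$ of the translate by $\pi(n_2)$ of the limit set of $\rho(D_2)$. By the positivity of $\mu$, the points $\pi(n_1)^{-1}\pi(n_2)$ become dense in a fixed neighborhood of the identity as $M\to\infty$. If all these subgroups had the same limit set, this would contradict uniform porosity.
\end{proof}

\section{Real hyperbolic lattices}\label{sec:real}

We need a flexible model in $SO_0(4,1)$ with positive Euler characteristic. Each polygon group will contribute a fixed positive amount to $\chi$. The rigid groups will be Kleinian groups close to a degenerate one, so that they have room for arbitrarily many polygons at a fixed cost.

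Write $\R^{n,1}=V_0\oplus V_1$ with $V_0=\R^{2,1}$ and $V_1=\R^{n-2}\supset\R^2$. Let $\H^4$ correspond to $V_0\oplus\R^2$, and take $o=(0,0,1)\in V_0$. Given $A>1$ and $\beta\in[-1,1]$, let
\[u_j=(\cosh t\cos\tfrac{\pi j}4,\ \cosh t\sin\tfrac{\pi j}4,\ \sinh t)\in V_0\qquad(j\in\Z/8),\]
with $t>0$ chosen so that $\la u_j,u_{j+1}\ra=-A$. Let $w_j\in\R^2$ be unit vectors that depend only on the parity of $j$, with $\la w_j,w_{j+1}\ra=\beta$. Let $a_j$ be the rotation by $2\pi/9$ in the oriented plane $(u_j,w_j)$. This gives a representation of the polygon group with $p=8$ and $q=9$.

The group $W_j$ preserves the hyperplane $H_j\subset\H^4$ spanned by $u_{j-1}$, $u_j$ and $\R^2$. It acts there as the group generated by two rotations whose axes are at distance $\operatorname{arccosh}A$, with twist determined by $\beta$. Every pair of rotations of $\H^3$ by $2\pi/9$, with axes a positive distance apart, arises in this way from some $(A,\beta)$. We call $(A,\beta)$ its \emph{invariants}, and the midpoint of the common perpendicular of the axes its \emph{center}. Let $o_j\in H_j$ be the center for $W_j$.

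\begin{lemma}\label{lem:octagon}
For all large $A$ and all $\beta$, this representation of $R$ is convex cocompact, and flexible in $SO_0(n,1)$. There are $b,c>0$, locally uniform in $(A,\beta)$, such that the hyperplanes $gH_j$, $gW_j\in R/W_j$, are pairwise at distance at least $b$, and the common perpendicular from $H_j$ to any other one starts within $c$ of $W_jo_j$.
\end{lemma}

\begin{proof}
Let $X_j$ be the union of the two half--spaces $\la x,\sin\frac\pi9\,u_j\pm\cos\frac\pi9\,w_j\ra\geq0$. Its complement is a fundamental wedge for $\la a_j\ra$. As $A\to\infty$ the $X_j$ shrink to eight distinct ideal points, and $H_j$ converges to a hyperplane through exactly two of them. So for large $A$ the closures of the $X_j$ are disjoint from each other, and the closure of $H_j$ misses that of $X_l$ for $l\neq j-1,j$. The $H_j$ are pairwise ultraparallel, since they are orthogonal to a plane along alternate sides of a right--angled $16$--gon. Ping--pong shows that $R$ is convex cocompact. It also shows that, up to $W_j$, every other hyperplane is some $H_l$ or lies in some $X_l$ with $l\neq j-1,j$. This gives $b$ and $c$.

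Let $J$ be conjugation by the rotation by $\pi/4$ of $V_0$, together with an involution $\iota\in O(V_1)$ that takes $w_1$ to $w_2$. If $w_2=\pm w_1$, choose $\iota$ so that the eigenspace containing $w_1$ is a line. Identify $\g$ and its dual with $\wedge^2\R^{n,1}$.

The annihilator of $\z_1$ is $P\wedge P^\perp$, where $P$ is spanned by $u_1$ and $w_1$. Both it and the fixed space of $J$ respect the splitting $\wedge^2V_0\oplus(V_0\otimes V_1)\oplus\wedge^2V_1$. In the first two summands the fixed vectors lie in $\wedge^2(o^\perp\cap V_0)$ and $o\otimes V_1$. No nonzero one lies in $P\wedge P^\perp$, as $u_1$ is neither parallel nor orthogonal to $o$. In the third, a nonzero fixed vector $w_1\wedge v$ would give a plane containing $w_1$ on which $\iota=\pm1$, which we excluded. This proves (F1).

The eigenvalues of $J^2$ on $\g$ are $1$ and $\pm i$, so $1-J^2+J^4-J^6=0$. Hence for each $\eta\in\g$ the vector
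\[(\eta,0,-J^2\eta,0,J^4\eta,0,-J^6\eta,0)\]
lies in $Z$. Take any nondegenerate $J$--invariant Gaussian on $Z$, and let $Q$ be the covariance of its first entry. Add to it the displayed vector, with $\eta$ an independent Gaussian of covariance $\sum_{k=1}^8\Ad(a_1^k)Q$, and also an independent copy of the $J$--translate of that vector. The sum satisfies (F2).
\end{proof}

\begin{lemma}\label{lem:kleinian}
There are invariants $(A,\beta)$, with $A$ as large as we wish, such that for each $L$ there is $\chi_0$ with the following property. For every $k$ there is a convex cocompact, virtually free group $D<PSL(2,\C)$ with $\chi(D)=\chi_0$ that contains subgroups $W^1,\dots,W^k$ such that:
\begin{enumerate}
\item each $W^j$ is generated by two rotations by $2\pi/9$, with invariants as close as we wish to $(A,\beta)$ and with center $c_j$;
\item the sets $gW^jc_j$, for $j\leq k$ and $gW^j\in D/W^j$, are pairwise at distance at least $L$.
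\end{enumerate}
\end{lemma}

\begin{proof}
Let $F=\Z_9*\Z_9*\Z_9$ be the group of a once punctured sphere with three cone points of order $9$, and let $f$ be a pseudo--Anosov map of this orbifold. Thurston's proof of hyperbolization for fibered manifolds \cite{Ot01} shows that the quasi--Fuchsian representations with boundaries $(f^{-l}X,f^lX)$ subconverge to the fiber group of a lattice $F\rtimes\la t\ra<PSL(2,\C)$. (Apply it to a torsion--free characteristic subgroup of finite index. The representations extend to $F$, and so does their limit.)

Each quasi--Fuchsian representation is in turn a limit of faithful convex cocompact ones. To see this, open the cusp of the Fuchsian group into a funnel, restrict the Beltrami coefficient to a large compact part of a fundamental domain, and propagate it by the new group. So there are faithful convex cocompact representations $\rho_l$ of $F$ that converge to the inclusion.

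The limit is tame, and its limit set is the whole sphere. By Canary's theorem \cite[Theorem 9.2]{Ca96}, applied to a torsion--free subgroup of finite index, algebraic convergence to such a group is also geometric. With J\o rgensen's inequality this gives:
\begin{equation}\label{strong}
\text{if $\rho_l(g_l)$ is bounded, then $g_l\in F$ takes finitely many values.}
\end{equation}

Choose two rotations by $2\pi/9$ in $F$ with distant axes. Let $W$ be the group they generate, $(A,\beta)$ their invariants and $c_0$ their center. Only finitely many elements of $F\rtimes\la t\ra$ move $c_0$ by at most $L+2$. Finitely generated subgroups of $F$ are separable. So there are a finite index subgroup $F'\leq F$ containing $W$, and a power $t'$ of $t$ normalizing $F'$, such that those of these elements that lie in $F'\rtimes\la t'\ra$ belong to $W$. Put $\chi_0=\chi(F')$.

In $F'$, the subgroups $t'^jWt'^{-j}$ with centers $t'^jc_0$ satisfy (2) with $L+2$, for all $j$ at once. Given $k$, let $D=\rho_l(F')$ and $W^j=\rho_l(t'^jWt'^{-j})$. For large $l$, algebraic convergence gives (1), and \eqref{strong} gives (2).
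\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Take $(A,\beta)$ from Lemma \ref{lem:kleinian}, and let $b,c$ be the constants of Lemma \ref{lem:octagon} for a compact neighborhood of it. Choose $L$ with $\sinh(b/2)\sinh(L/2-c)>2$. Then choose $k>72|\chi_0|$ and the group $D$.

Form a graph of groups with eight copies $D_1,\dots,D_8$ of $D$ and with polygon groups $R^1,\dots,R^k$, in which $W_i<R^j$ is identified with $W^j<D_i$. Since $\chi(R)-8\chi(W_1)=1-8/9$, its fundamental group $\L$ has
\[\chi(\L)=8\chi_0+k/9>0.\]
Represent $R^j$ as above, with the invariants of $W^j$. For each edge there is an isometry from $\H^3$ to $H_i$ that matches the two pairs of rotations, and it extends to an element of $SO_0(4,1)$. These isometries define $\rho\colon\L\to SO_0(4,1)$. They also define an equivariant family of hyperplanes $H_v$, indexed by the rigid vertices of the Bass--Serre tree.

We check that $\rho$ is convex cocompact. Take $x\in H_{v_0}$ and $\lambda\in\L$, and let $v_0,v_1,\dots,\lambda v_0$ be the rigid vertices along a geodesic in the tree. Join $x$ to $\rho(\lambda)x$ by the common perpendiculars of the consecutive hyperplanes, connected by segments inside the hyperplanes. This path turns through right angles. Apart from the first and the last, its segments have lengths alternately at least $b$ and at least $L-2c$.

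If two such consecutive segments have lengths $l$ and $l'$, their perpendicular bisectors are at distance $\operatorname{arccosh}(\sinh\frac l2\sinh\frac{l'}2)$. So the bisectors are nested, and the path is a uniform quasigeodesic. Each turning point is within $c$ of the orbit of a center under the corresponding coset of an edge group, and the vertex groups are convex cocompact. Hence the length of the path is bounded below by a linear function of $|\lambda|$.

Thus $(\L,\rho)$ is a flexible model in $SO_0(n,1)$ for every $n\geq4$. By Theorem \ref{thm:transfer}, every lattice contains a convex cocompact copy of a torsion--free finite index subgroup $\L'\leq\L$. This group is virtually special and has cohomological dimension two, so $b_2^{(2)}(\L')\geq\chi(\L')>0$.

Fisher, Linton and S\'anchez-Peralta \cite{FLS26} proved that a finitely generated, virtually RFRS group of rational cohomological dimension at most two is coherent if and only if its second $L^2$--Betti number vanishes. Virtually special groups are virtually RFRS \cite{Ag08}, so $\L'$ is incoherent.
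\end{proof}

\section{Complex hyperbolic lattices}\label{sec:complex}

Here we use the graph product over a hexagon
\[\L=\la a_1,a_2,a_3,b_1,b_2,b_3\mid a_i^4,\ b_i^6,\ [a_i,b_j]\ (i\neq j)\ra,\qquad\chi(\L)=0.\]
It is a graph of groups with one polygon group $R=\la a_1,a_2,a_3\ra$ and three rigid groups $D_i=\la a_j,a_l\ra\times\la b_i\ra$, where $\{i,j,l\}=\{1,2,3\}$. These subgroups are retracts of $\L$, hence undistorted.

For $A>1$ put $B=A/(A-1)$. Let $e_1,e_2,e_3$ be a basis of $\C^{2,1}\subset\C^{n,1}$ with $\la e_i,e_i\ra=1$ and $\la e_i,e_j\ra=-B$. Let $u_i$ be the unit vector in the direction of $e_i-A(e_j+e_l)$. It is orthogonal to $e_j$ and $e_l$. Let $\rho(a_i)$ and $\rho(b_i)$ be the complex reflections that multiply $u_i$ by $\sqrt{-1}$ and $e_i$ by $\omega=e^{\pi\sqrt{-1}/3}$, respectively.

\begin{lemma}\label{lem:hexagon}
For $A$ slightly larger than $\sqrt2$, the representation $\rho$ is convex cocompact.
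\end{lemma}

\begin{proof}
Consider the connected graph with vertices $gD_i$ and edges $\{gD_i,gD_j\}$, $i\neq j$. For a negative vector $z\in\C^{2,1}$ put $\psi(gD_i)=|\la z,\rho(g)e_i\ra|$.

The neighbors of $w=D_1$ form six \emph{sheets}, permuted by $b_1$. Each sheet is a copy of the Bass--Serre tree of $\la a_2,a_3\ra$. Put $s=\sqrt{B^2-1}$. For a neighbor $v=gD_j$ with $g\in D_1$, the vector $\rho(g)e_j$ is a unit multiple of $-Be_1+sf_v$, where $f_v\perp e_1$ and $\la f_v,f_v\ra=-1$. A change of sheet multiplies $f_v$ by a power of $\omega$. If $u,m,v$ are consecutive vertices in a sheet, then
\begin{equation}\label{rec}
\la f_u,f_m\ra=-A,\qquad f_v=\zeta f_u+(1-\zeta)Af_m,\qquad\zeta\in\{-1,\pm\sqrt{-1}\}.
\end{equation}
So for $A\geq\sqrt2$, the numbers $g_l=|\la f_0,f_l\ra|$ along a geodesic in the tree satisfy $g_1=A$, $g_2\geq\sqrt5$ and $g_{l+1}\geq\sqrt2Ag_l-g_{l-1}$. Hence $g_l>3$ for $l\geq3$, and $g_l$ grows exponentially if $A>\sqrt2$.

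\begin{claim}
For $A$ near $\sqrt2$ there is $\kappa>1$ with the following property. If $\psi(w)>0$, and $u,v$ are distinct nonadjacent neighbors of $w$ with $\psi(u),\psi(v)\leq\kappa\psi(w)$, then $u$ and $v$ have a common neighbor $m$ with $\psi(m)<\psi(w)$.
\end{claim}

Scale $z$ so that $z=e_1+y$ with $y\perp e_1$, so $\la y,y\ra\leq-1$. Put $t_v=\la y,f_v\ra$. Then $|t_v|\geq1$ and $\psi(v)/\psi(w)=|st_v-B|$. We treat the case $A=\sqrt2$, $\kappa=1$. The contradictions and the conclusion below come from strict inequalities for finitely many pairs $(u,v)$ modulo $D_1$, with bounded $t_u,t_v,t_m$. So they persist for nearby $(A,\kappa)$.

Put $c=B/s$, so that $c^2=2/(2\sqrt2-1)<1.1$. Both $t_u$ and $t_v$ lie in the disc $|t-c|\leq1/s$, that is,
\begin{equation}\label{disc}
|t|^2-2c\re t+1\leq0.
\end{equation}
Let $g=-\la f_u,f_v\ra$. The triangle inequality in the complex geodesic $e_1^\perp$ gives $|g|\leq2(c+1/s)^2-1=4A-3<2.7$. So the distance from $u$ to $v$ in the tree, ignoring sheets, is at most two. If it is two, then $\zeta=\pm\sqrt{-1}$ in \eqref{rec}. It is not zero, since $|\arg t|<\pi/6$ on the disc.

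Suppose $u$ and $v$ lie in different sheets. Then either $|g|^2=2$ and $\re g\leq\sqrt2/2$, or $|g|^2=5$ and $\re g\leq1+\sqrt3/2$. The Gram determinant of $y,f_u,f_v$ vanishes, which gives
\[|g|^2-1\leq2\re(gt_u\bar t_v)-|t_u|^2-|t_v|^2.\]
Write $t_u=x+d$ and $\bar t_v=x-d$. Divide by two, and subtract from the right side five times the average of the left sides of \eqref{disc}. The terms in $d$ are nonpositive, so
\[\frac{|g|^2+9}2\leq\re(gx^2)-6|x|^2+10c\re x\leq\frac{25c^2(6+\re g)}{36-|g|^2}.\]
Thus $(|g|^2+9)(36-|g|^2)\leq55(6+\re g)$. In the two cases this would give $374<370$ and $434<433$, which is absurd.

So $u,m,v$ are consecutive in one sheet. By \eqref{rec}, $|t_m-c/\sqrt2|\leq1/s$. As $1/s^2=c^2-1$ and $|t_m|\geq1$, we get
\[2c\re t_m\geq\sqrt2\,(|t_m|^2+1-c^2/2)>|t_m|^2+1.\]
This says that $\psi(m)<\psi(w)$, and proves the claim.

Now take $A>\sqrt2$, and $z=f_{D_2}$. Then $\psi(D_1)=0$, and $\psi\geq s$ on the neighbors of $D_1$. For $v\neq D_1$, let the \emph{parent} of $v$ be a neighbor closer to $D_1$ on which $\psi$ is smallest. We show by induction that $\psi(v)>\kappa\psi(w)$, where $w$ is the parent of $v$. If this failed, the claim would apply to $v$ and the parent $u$ of $w$. Their common neighbor $m$ would contradict the choice of $w$.

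Let $l$ be the tree distance between $u$ and $v$ among the neighbors of $w$. Since $t_u$ is bounded, $|t_v|$ is at least a constant times $g_l$. Hence $\log(\psi(v)/\psi(w))\geq c'(1+l)$ for some $c'>0$. Edges of our graph are cosets of the groups $\la a_i\ra$, and the cosets $\{u,w\}$ and $\{w,v\}$ are at word distance $O(1+l)$. Given $g\in\L$, sum these estimates along the chain of parents of $gD_1$. The same lower bound for $|t_v|$ applies to the first edge of the chain and to the final edge $\{gD_1,gD_2\}$. It follows that $\max(\psi(gD_1),\psi(gD_2))$, and hence $\|\rho(g)\|$, grows exponentially with $|g|$.
\end{proof}

\begin{lemma}\label{lem:flexC}
The restriction of $\rho$ to $R$ is flexible in $U(n,1)$.
\end{lemma}

\begin{proof}
Let $J$ permute the $e_i$ cyclically. Fix a real form of $\C^{n,1}$ containing the $e_i$, and write $\g=\mathfrak h\oplus\mathfrak q$ for the real and the imaginary matrices. The complement of $\z_i$ under the trace form is $\m_i=\{vu_i^*-u_iv^*\mid v\perp u_i\}$. On it $a_i$ has square $-1$ and exchanges $\m_i\cap\mathfrak h$ with $\m_i\cap\mathfrak q$. For $j\neq l$ we have
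\[\m_j\cap\m_l=\R(u_lu_j^*-u_ju_l^*)\subset\mathfrak h.\]
So $\m_1\cap\m_2\cap\m_3=0$, which gives (F1). It also follows that $\mathfrak q\subset\z_j+\z_l$.

Call $\xi\in Z$ \emph{pure} if each $\xi_i$ lies in $\z_i$ or in $\m_i$. Under $SO_0(2,1)$, the space $\mathfrak h$ is a sum of trivial pieces and copies of $\R^{2,1}$. In each copy, $\z_i$ and $\m_i$ cut out $\R u_i$ and $u_i^\perp$ in some order. Since $u_j^\perp+u_l^\perp=\R^{2,1}$, the space $Z\cap\mathfrak h^3$ has a basis of pure vectors.

For each entry $\xi_i\in\m_i$ of each of these vectors, add a vector of $Z\cap\mathfrak q^3$ whose $i$--th entry is $\Ad(a_i)\xi_i$ and whose other entries lie in $\z_j$ and $\z_l$. Add also a basis of $Z\cap\prod\z_i$. The resulting family spans $Z$. Its sum with independent standard Gaussian coefficients satisfies (F2). Indeed, the covariance of the $i$--th entry is a sum of terms $\eta\otimes\eta$ with $\eta\in\z_i$ and of terms $\xi\otimes\xi+a_i\xi\otimes a_i\xi$ with $\xi\in\m_i$, and these are $a_i$--invariant.
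\end{proof}

The next lemma uses standard arguments, from \cite{DDJO07} for (1) and \cite{Wi04} for (2).

\begin{lemma}\label{lem:euler}
\begin{enumerate}
\item All $L^2$--Betti numbers of $\L$ vanish.
\item A finitely presented, torsion--free, noncyclic subgroup $P<\L$ of infinite index has $\chi(P)<0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The group $\L$ acts on a Fuchsian building, simply transitively on its hexagons, and the links are complete bipartite graphs $K_{4,6}$.

(1) An $L^2$ $2$--cycle is a function $f\in\ell^2\L$ that sums to zero on every coset of each $\la a_i\ra$ and $\la b_i\ra$. For $w$ in the right--angled Coxeter group of the hexagon, let $S_w\subset\L$ consist of the elements whose reduced words have type $w$. By induction on length, $|\sum_{S_w}f|=|f(1)|$. Hence $\|f\|^2\geq|f(1)|^2\sum_w|S_w|^{-1}$. The last sum is the growth series evaluated at $(1/3,1/5)$. It diverges, because its reciprocal there is $1-\frac34-\frac36+\frac6{24}=0$. So $f(1)=0$, and $f=0$ by translation. Thus $b_2^{(2)}=0$, and $\chi(\L)=0$ gives the rest.

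(2) Map a presentation complex of $P$ to the quotient of the building by $P$, and fold. This gives a compact immersed complex $K$ with fundamental group $P$. It is nonpositively curved, hence aspherical. Collapse its free faces. A vertex whose link has $E$ edges, and $k$ and $l$ vertices of the two types, contributes $\frac16(6-3k-3l+E)\leq\frac16((k-3)(l-3)-3)$ to $\chi(K)$. This is negative unless the link is two points or all of $K_{4,6}$, and in these cases it is zero. So $\chi(K)<0$ unless $K$ is a circle or $P$ has finite index.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
After passing to finite index, the lattice lifts to a torsion--free lattice $\G<SU(n,1)$, which is also a lattice in $U(n,1)$. By Lemmas \ref{lem:hexagon} and \ref{lem:flexC}, Theorem \ref{thm:transfer} applies. It gives convex cocompact subgroups $H,H'<\G$, isomorphic to finite index subgroups of $\L$, with different limit sets and with nonelementary intersection $P$. The group $P$ is quasiconvex in both, and has infinite index in at least one. So $b_1^{(2)}(P)\geq-\chi(P)>0$ by Lemma \ref{lem:euler}(2).

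Quasiconvex subgroups of virtually special hyperbolic groups are separable \cite{HW08}. So we may shrink $H$ and $H'$ to finite index subgroups containing $P$ in which all elements outside $P$ move $o$ as far as we wish. By the combination theorem of Gitik and Mart\'inez-Pedroza--Sisto \cite[Theorem 1]{MS12}, they then generate the amalgam $Q=H*_PH'$. The proof of that theorem shows that normal forms are quasigeodesics, so $Q$ is convex cocompact. By Wise's hierarchy theorem $Q$ is virtually special.

Lemma \ref{lem:euler}(1) and the Mayer--Vietoris sequence give $b_1^{(2)}(Q)=0$ and $b_2^{(2)}(Q)=b_1^{(2)}(P)>0$. Kielak's theorem \cite{Ki20} says that an infinite, finitely generated, virtually RFRS group with $b_1^{(2)}=0$ virtually algebraically fibers. So a finite index subgroup of $Q$ algebraically fibers. If the kernel were finitely presented, then $b_2^{(2)}(Q)$ would vanish by \cite[Theorem 7.2]{Lu02}.
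\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Coherence is unaffected by commensurability and by finite kernels. Fuchsian groups are coherent, and Kleinian groups are coherent by \cite{Sc73}. Theorems \ref{B} and \ref{C} cover $SO(n,1)$ for $n\geq4$ and $SU(n,1)$ for $n\geq2$.

The groups $Sp(n,1)$, $n\geq2$, and $F_4^{-20}$ reduce to these in a standard way. Their lattices are arithmetic \cite{Co92,GS92}, and are defined by diagonal Hermitian forms over a quaternion or an octonion algebra. Restricting the form to a quadratic subfield gives a rationally defined subgroup locally isomorphic to $SU(n,1)$ or $SU(2,1)$, respectively. The given lattice meets it in a lattice, which is incoherent by Theorem \ref{C}.
\end{proof}

We have not treated lattices of higher rank. Our subgroups also have infinite index, so they do not decide whether the lattices themselves virtually algebraically fiber. One question seems closer to the present methods.

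\begin{question}
Does Theorem \ref{thm:transfer} hold for every convex cocompact graph of free groups, without the flexibility hypothesis, as long as the group is Zariski dense?
\end{question}

\end{document}
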